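\documentclass[12pt,twoside]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{proposition*}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\begin{document}
\title{\bf Albert division algebras are cyclic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
\noindent
We prove that every Albert division algebra over an arbitrary field contains a cyclic cubic subfield. This settles a question posed by Albert in 1965.
\end{abstract}

\section{Introduction}
By a theorem of Wedderburn \cite{W}, a central associative division algebra of degree $3$ has a maximal subfield that is cyclic over the centre. In 1965, Albert \cite{A} asked for the analogue in exceptional Jordan algebras.
\vskip1mm
\emph{Must an Albert division algebra have a cubic subfield that is cyclic over the base field?}
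\vskip1mm
For first Tits constructions this follows from Wedderburn's theorem. Petersson and Racine (\cite{PR1}, Thm.~4) proved it when the base field contains the cube roots of unity, and Petersson \cite{P1} proved it in characteristic $3$. Over an arbitrary field, Thakur \cite{Th} showed that some \emph{isotope} of the algebra has such a subfield. The question itself is recorded as open by Petersson and Thakur in March 2026 (\cite{PT}, \S1). We answer it in full.

\begin{theorem*}
Every Albert division algebra over a field $k$ of arbitrary characteristic contains a cyclic cubic field extension of $k$.
\end{theorem*}

The proof is a computation in an associative algebra of degree $3$, and it uses no cohomological invariants. As in \cite{Th}, we start from a second Tits construction $J(B,\sigma,u,\mu)$. We look for an element whose generic minimal polynomial belongs to Shanks' pencil of cyclic cubics \cite{Sh}. Wedderburn's theorem, applied to $B$, realizes a conjugate pair of members of this pencil over the centre of $B$. A third member, which is split, is obtained by changing $\mu$ so that the Albert algebra becomes reduced. The main point is that these data determine a family of members of the pencil, parametrized by a conic, along which the scalar parameter of the construction runs through all admissible classes modulo reduced norms. One of these classes gives back the algebra we started with.

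The theorem has consequences for algebraic groups. The groups of type $F_4$ over $k$ are the automorphism groups $\mathbf{Aut}(A)$ of Albert algebras $A$, and cyclic cubic subfields of $A$ give subgroups of type $^3D_4$. Thakur's result produces such a subgroup in the structure group of a division algebra $A$, and it is used in his proof of the Tits--Weiss conjecture \cite{Th2}. We obtain one in $\mathbf{Aut}(A)$ itself. We end the paper with this and two other applications. The last of them determines, in characteristic not $2$ or $3$, exactly which discriminants of cubic subfields pass from the isotopes of $A$ to $A$.

In what follows, $k$ is an arbitrary field. General references for Albert algebras are \cite{GPR}, (\cite{KMRT}, Chap.~IX) and \cite{P0}.

\section{Preliminaries}
In this section we recall what we need about algebras of degree $3$, the second Tits construction and cyclic cubics. We also prove two elementary lemmas.

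\vskip2mm\noindent
{\bf (a). Associative algebras of degree $3$.}
Let $K$ be a quadratic \'etale $k$-algebra with conjugation $\gamma\mapsto\bar\gamma$. Put $\tr(\gamma)=\gamma+\bar\gamma$ and $K^1=\{\gamma\in K\mid\gamma\bar\gamma=1\}$. We apply $\tr$ to polynomials in $K[X]$ coefficientwise. Let $(B,\sigma)$ be a central simple algebra of degree $3$ with unitary involution and centre $K$, and write $b^*=\sigma(b)$. We denote the reduced norm, reduced trace and adjoint of $B$ by $N$, $T$ and $\sharp$, and we put $S(y)=T(y^\sharp)$. The following identities hold in all scalar extensions:
\begin{gather}
yy^\sharp=y^\sharp y=N(y),\qquad (yz)^\sharp=z^\sharp y^\sharp,\qquad y^{\sharp\sharp}=N(y)y,\notag\\
y^\sharp=y^2-T(y)y+S(y),\label{adj}\\
N(y+z)=N(y)+T(y^\sharp z)+T(z^\sharp y)+N(z).\label{pol}
\end{gather}
Every $K/k$-involution of $B$ commutes with $\sharp$ and conjugates the values of $N$ and $T$. For $y\in B$ we set
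\[
\chi_y=N(X+y)=X^3+T(y)X^2+S(y)X+N(y)\in K[X].
\]

\vskip1mm\noindent
{\bf (b). The second Tits construction.}
Let $u=u^*\in B^\times$ and $\mu\in K^\times$ satisfy $N(u)=\mu\bar\mu$. The Albert algebra $A=J(B,\sigma,u,\mu)$ has underlying space $(B,\sigma)_+\oplus B$, where $(B,\sigma)_+$ is the space of symmetric elements. Its unit is $(1,0)$ and its norm is
\begin{equation}\label{norm}
N_A(a,b)=N(a)-T(abub^*)+\tr(\mu N(b)).
\end{equation}
For $\xi\in A$ we set $\chi_\xi=N_A(X\cdot1+\xi)\in k[X]$. This is the generic minimal polynomial of $-\xi$. We use the following standard facts (see \cite{Mc}, \cite{GPR}, or \cite{KMRT}, \S39).
\begin{itemize}
\item[(i)] Every Albert algebra over $k$ arises in this way, and $(B,\sigma)_+$ is a subalgebra of $A$. If $K=k\times k$, then $(B,\sigma)_+\cong B_0^+$ for a central simple $k$-algebra $B_0$ of degree $3$.
\item[(ii)] $A$ is a division algebra if and only if $N_A$ is anisotropic; otherwise it is reduced. If $A$ is a division algebra, then $\mu\notin N(B^\times)$. If in addition $K$ is a field, it follows that $B$ is a division algebra.
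\item[(iii)] If $A$ is a division algebra and $\xi\in A\setminus k$, then $\chi_\xi$ has no root in $k$, and the subalgebra $k[\xi]$ is a cubic field isomorphic to $k[X]/(\chi_\xi)$.
\item[(iv)] For $b\in B^\times$, the map $(a,y)\mapsto(a,yb)$ is an isomorphism from $J(B,\sigma,bub^*,N(b)\mu)$ onto $J(B,\sigma,u,\mu)$.
\end{itemize}

\vskip1mm\noindent
{\bf (c). Cyclic cubics.}
Let $\cS\subset k[X]$ be the $k$-span of $X^3-3X-1$ and $X^2+X$. Its monic cubics are the ``simplest cubics'' of Shanks \cite{Sh}. For a field extension $F/k$, a monic cubic $f\in F[X]$ lies in the $F$-span $F\cS$ if and only if $f(0)=-1$ and $f(-1)=1$. We need two classical properties, valid in every characteristic.
\begin{itemize}
\item[(i)] \emph{If $f\in\cS$ is an irreducible cubic, then $k[X]/(f)$ is cyclic over $k$.}

Both generators of $\cS$, and hence $f$, satisfy $(X+1)^3f(-1/(X+1))=-f(X)$. So if $t$ is a root of $f$, then $-1/(t+1)$ is a root as well. It differs from $t$ because $t^2+t+1\ne0$. Thus the cubic field $k(t)$ has a nontrivial $k$-automorphism.
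\item[(ii)] \emph{A cyclic cubic field extension $M/F$ contains an element $x\notin F$ with $N_{M/F}(X+x)\in F\cS$.}

Let $\varphi$ generate the Galois group. Its eigenspaces in $M$ have dimension at most $1$, so some $y\ne0$ of trace zero is not an eigenvector. Then $x=-\varphi(y)/y$ lies outside $F$ and has norm $-1$, while $x-1=\varphi^2(y)/y$ has norm $1$.
\end{itemize}

\vskip1mm\noindent
{\bf (d). Skew parameters.}
For the rest of this section, $K$ is a field and $B$ is a division algebra. Then $k$ is infinite, and so is $K^1\cong K^\times/k^\times$. Fix $\iota\in K^\times$ with $\bar\iota=-\iota$; in characteristic $2$ we may take $\iota=1$. Call $s\in B$ \emph{skew} if $s^*=-s$. Two nonzero skew elements $s,s'$ are \emph{similar}, written $s\sim s'$, if $s'=c\,gsg^*$ with $c\in k^\times$ and $g\in B^\times$.

If $s\neq0$ is skew, then $\overline{N(s)}=-N(s)$. So for $\epsilon\in K^1$ we can form
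\[
J[s,\epsilon]:=J(B,\sigma,-s^\sharp,\epsilon N(s)).
\]
For $c\in k^\times$ and $\eta\in K^1$, taking $b=c\eta$ in {\bf (b)}-(iv) gives
\begin{equation}\label{cubes}
J[cs,\epsilon\eta^3]\cong J[s,\epsilon].
\end{equation}
Taking $b=g^{*\sharp}$ and $b=\iota/\mu$ gives, respectively,
\[
J[gsg^*,\epsilon]\cong J[s,\epsilon N(g)/\overline{N(g)}],\qquad
J[\iota u^{-1},\bar\mu/\mu]\cong J(B,\sigma,u,\mu).
\]
Consequently,
\begin{equation}\label{param}
s\sim\iota u^{-1}\quad\Longrightarrow\quad J(B,\sigma,u,\mu)\cong J[s,\epsilon]\ \text{ for some }\epsilon\in K^1.
\end{equation}

Now let $m\in B$, and let $\beta\in K$ satisfy $\tr(\beta)=1$. Put
\begin{equation}\label{aUnu}
\delta=m-m^*,\quad a=\beta m+\bar\beta m^*,\quad U=-\beta\bar\beta\delta^\sharp,\quad \nu=\beta\bar\beta^2N(\delta).
\end{equation}
Then $a=a^*$, $m=a+\bar\beta\delta$ and $m^*=a-\beta\delta$. Expand $\beta\chi_m+\bar\beta\chi_{m^*}$ by \eqref{pol}. The terms linear in $\delta$ cancel, and we obtain
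\begin{equation}\label{basic}
\tr(\beta\chi_m)=N(X+a)-T((X+a)U)+\tr(\nu).
\end{equation}
Comparing this with \eqref{norm} lets us prescribe the polynomial $\chi_\xi$.

\begin{lemma}\label{element}
Let $g,h\in B$ and $\beta\in K^\times$. Suppose that $s=hg^*-gh^*$ is nonzero and that $J[s,\beta/\bar\beta]$ is a division algebra. Then this algebra contains an element $\xi\notin k$ such that $\chi_\xi$ is a $k$-multiple of $\tr(\beta N(Xg+h))$.
\end{lemma}
\begin{proof}
Since $s\neq0$, we have $g\ne0$. Put $\lambda=\tr(\beta N(g))$. If $\lambda=0$, then $(\beta/\bar\beta)N(s)=N(-g^*g^{-1}s)$, contrary to {\bf (b)}-(ii). So $\lambda\ne0$.

Apply \eqref{aUnu} and \eqref{basic} to $m=g^{-1}h$, with $\beta N(g)/\lambda$ in place of $\beta$. Here $\delta=g^{-1}s(g^*)^{-1}$. With $b=\bar\beta g^*/\lambda\neq0$ we find
\[
U=-\frac{\beta\bar\beta}{\lambda^2}\,g^*s^\sharp g=b(-s^\sharp)b^*,\qquad
\nu=\frac{\beta\bar\beta^2}{\lambda^3}\,\overline{N(g)}N(s)=\frac{\beta}{\bar\beta}\,N(s)N(b).
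\]
By \eqref{norm}, the element $\xi=(a,b)$ satisfies $\chi_\xi=\lambda^{-1}\tr(\beta N(Xg+h))$.
\end{proof}

The second lemma realizes the split member $X^2+X$ of $\cS$ in each similarity class.

\begin{lemma}\label{start}
For every skew $s\ne0$ there is an $m\in B$ such that $m-m^*\sim s$ and $\tr(\iota\chi_m)\in k\cdot(X^2+X)$.
\end{lemma}
\begin{proof}
Consider the $K/k$-involution $y^\dagger=sy^*s^{-1}$. Its symmetric elements span $B$ over $K$, so two of them, $a_1$ and $a_2$, do not commute. Fix $\gamma\in K\setminus k$ and put $y_i=(a_i+\gamma)(a_i+\bar\gamma)^{-1}$. Then $y_i^\dagger=y_i^{-1}$ and $K[y_i]=K[a_i]$. Hence $g=y_1y_2y_1^{-1}y_2^{-1}$ satisfies $g\ne1$, $g^\dagger=g^{-1}$ and $N(g)=1$.

Put $m_0=(1-g)^{-1}s$. Then $m_0^*=-(1-g^{-1})^{-1}s=gm_0$. It follows that $m_0-m_0^*=s$ and $N(m_0)\in k^\times$. In particular, the skew element
\[
s'=m_0^\sharp-m_0^{*\sharp}=N(m_0)\bigl(m_0^{-1}-(m_0^*)^{-1}\bigr)
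\]
is nonzero.

For $0\ne z\in B$, the function $b\mapsto T(bzb^*)$ does not vanish on $B$. Otherwise $T(bzb'^*)+T(b'zb^*)=0$ for all $b,b'$. Replacing $b$ by $\gamma b$ would then give $T(bzb'^*)=0$ for all $b,b'$, and so $z=0$. Now consider
\[
t_1(b)=T(bsb^*),\qquad t_2(b)=T(b^{*\sharp}s'b^\sharp).
\]
Since $b^\sharp=N(b)b^{-1}$ for $b\neq0$, both are nonzero polynomial functions on the $k$-space $B$. As $k$ is infinite, we can choose $b$ such that $t_1=t_1(b)$ and $t_2=t_2(b)$ are both nonzero. We have $\bar t_i=-t_i$, so $c=t_1/t_2\in k^\times$. For $m=c\,bm_0b^*$ we get $m-m^*=c\,bsb^*$, $N(m)\in k$ and
\[
\tr(\iota\chi_m)=\iota(\chi_m-\chi_{m^*})=\iota(ct_1X^2+c^2t_2X)=\iota ct_1(X^2+X).\qedhere
\]
\end{proof}

\section{Proof of the theorem}
The theorem rests on the following proposition. We state it for an arbitrary space of polynomials, since it is used again in Corollary~\ref{disc}.

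\begin{proposition*}
Let $A=J(B,\sigma,u,\mu)$ be an Albert division algebra, where the centre $K$ of $B$ is a field. Let $\cL\subset k[X]$ be a $k$-subspace. Assume that
\begin{itemize}
\item[\rm(1)] there is an $x\in B\setminus K$ with $\chi_x\in K\cL$;
\item[\rm(2)] there are $m\in B$ and $\beta\in K^\times$ with $m-m^*\sim\iota u^{-1}$ and $\tr(\beta\chi_m)\in\cL$.
\end{itemize}
Then there is a $\xi\in A\setminus k$ with $\chi_\xi\in\cL$.
\end{proposition*}

\begin{proof}
If $x=x^*$, take $\xi=(x,0)$. So assume that $d=x-x^*$ is nonzero. By hypothesis (1),
\begin{equation}\label{inL}
\tr(\gamma\chi_x)\in\cL\quad\text{and}\quad\tr(\gamma\chi_{x^*})\in\cL\qquad\text{for all }\gamma\in K.
\end{equation}
Suppose that $m=x$ or $m=x^*$. Then $d\sim\iota u^{-1}$. By \eqref{param} and Hilbert's Theorem 90, $A\cong J[d,\gamma/\bar\gamma]$ for some $\gamma\in K^\times$, and Lemma~\ref{element} with $(g,h)=(1,x)$ finishes the proof. So we also assume that $m\ne x,x^*$.

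\vskip1mm\noindent
\emph{Step 1: coordinates adapted to $x$.}
Since $d$ is skew, $y^\tau=dy^*d^{-1}$ defines a $K/k$-involution $\tau$ of $B$. For $p,q\in B$ put
\begin{equation}\label{gh}
g=p+q,\qquad h=px+qx^*.
\end{equation}
Then
\begin{equation}\label{skew}
hg^*-gh^*=pdp^*-qdq^*=(pp^\tau-qq^\tau)d.
\end{equation}
Write $Z=X+x$ and $Z^*=X+x^*=Z-d$. Define a $k$-subspace $W$ of $B$, and for $\gamma\in K$ an element $\omega(p,q,\gamma)$ of $B$, by
\[
W=\{w\in B\mid \tr T(Z^\sharp wd)\in\cL\},\qquad
\omega(p,q,\gamma)=\gamma p^\sharp q+\bar\gamma p^\tau q^{\tau\sharp}.
\]
We claim that
\begin{equation}\label{crit}
\tr(\gamma N(Xg+h))\in\cL\quad\Longleftrightarrow\quad\omega(p,q,\gamma)\in W.
\end{equation}
Indeed, $Xg+h=pZ+qZ^*$, so \eqref{pol} gives
\begin{align*}
N(Xg+h)&=N(p)\chi_x+T(Z^\sharp p^\sharp qZ^*)+T(Z^{*\sharp}q^\sharp pZ)+N(q)\chi_{x^*}\\
&=\bigl(N(p)+T(p^\sharp q)\bigr)\chi_x+\bigl(N(q)+T(q^\sharp p)\bigr)\chi_{x^*}\\
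&\qquad-T(Z^\sharp p^\sharp qd)+T(Z^{*\sharp}q^\sharp pd).
\end{align*}
The conjugate of the last term is $-T(dp^*q^{*\sharp}Z^\sharp)=-T(Z^\sharp p^\tau q^{\tau\sharp}d)$. Together with \eqref{inL}, this shows that
\[
\tr(\gamma N(Xg+h))\equiv-\tr T\bigl(Z^\sharp\,\omega(p,q,\gamma)\,d\bigr)\pmod{\cL},
\]
which proves \eqref{crit}.

\vskip1mm\noindent
\emph{Step 2: there are $w\in W$, $\kappa\in k^\times$ and $\rho_0\in K^\times$ such that $D=w^\tau w-\kappa$ satisfies}
\begin{equation}\label{D}
Dd\sim\iota u^{-1},\qquad N(D)=\rho_0\bar\rho_0.
\end{equation}
Take $p=(m-x^*)d^{-1}$ and $q=1-p=(x-m)d^{-1}$. Both are nonzero, and \eqref{gh} gives $(g,h)=(1,m)$. By \eqref{crit} and hypothesis (2), the element $w=\omega(p,q,\beta)$ lies in $W$. Put
\[
r=pp^\tau-qq^\tau=1-q-q^\tau.
\]
Then $r^\tau=r$, and $rd=m-m^*$ by \eqref{skew}. In particular $N(r)\in k^\times$.

Let $H=q^{-1}pp^\tau(q^\tau)^{-1}$, so that $H^\tau=H$. Multiplying out, we get
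\begin{align*}
w^\tau w&=(\bar\beta q^\tau p^{\tau\sharp}+\beta q^\sharp p)(\beta p^\sharp q+\bar\beta p^\tau q^{\tau\sharp})\\
&=\beta\bar\beta N(qq^\tau)(H^\sharp+H)+\tr(\beta^2N(pq)).
\end{align*}
By \eqref{adj}, $H^\sharp+H=(H-1)^\sharp+T(H)-1$, and $T(H)\in k$. Moreover $H-1=q^{-1}r(q^\tau)^{-1}$, so $N(qq^\tau)(H-1)^\sharp=q^\tau r^\sharp q$. Hence
\[
w^\tau w=\beta\bar\beta\,q^\tau r^\sharp q+\kappa_1\qquad\text{with }\kappa_1\in k.
\]
From $p=r+q^\tau$ and $p^\tau=r+q$ we obtain
\[
pr^\sharp p^\tau=q^\tau r^\sharp q+N(r)(r+q+q^\tau)=q^\tau r^\sharp q+N(r).
\]
So we also have $w^\tau w=\beta\bar\beta\,pr^\sharp p^\tau+\kappa_2$, where $\kappa_2=\kappa_1-\beta\bar\beta N(r)\ne\kappa_1$. Let $\kappa$ be a nonzero one among $\kappa_1,\kappa_2$. Then $D=\beta\bar\beta\,yr^\sharp y^\tau$ with $y=q^\tau$ or $y=p$. Setting $z=\beta yr^{-1}$, we get
\[
Dd=N(r)\,zrz^\tau d=N(r)\,z(m-m^*)z^*.
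\]
Thus \eqref{D} holds with $\rho_0=\beta^3N(y)N(r)$.

\vskip1mm\noindent
\emph{Step 3: a family of solutions parametrized by a conic.}
Keep $w,\kappa,D$ fixed, and put $\theta=w^\tau w$ and $n=N(w)$. For any $\rho\in K$ with $\rho\bar\rho=N(D)$, define
\[
\alpha=\frac{n-\rho}{\kappa}\in K,\qquad c=2\kappa+\alpha\bar\alpha-T(\theta)\in k,\qquad P=\alpha w^\tau-w^\sharp\in B.
\]
We claim that
\begin{equation}\label{family}
PP^\tau-DD^\tau=cD,\qquad \omega(P,D,\bar\rho)\in kw.
\end{equation}
The equation $\rho\bar\rho=N(\theta-\kappa)$ reads
\[
(n-\alpha\kappa)(\bar n-\bar\alpha\kappa)=n\bar n-\kappa S(\theta)+\kappa^2T(\theta)-\kappa^3.
\]
Cancel $n\bar n$ and divide by $\kappa$. With $\kappa'=\kappa-c$, the definition of $c$ and the resulting equation become
\begin{equation}\label{TS}
T(\theta)=\kappa+\kappa'+\alpha\bar\alpha,\qquad S(\theta)=\kappa\kappa'+\alpha\bar n+\bar\alpha n.
\end{equation}
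Since $w^\sharp w^{\tau\sharp}=\theta^\sharp$, equations \eqref{adj} and \eqref{TS} give
\begin{equation}\label{PP}
PP^\tau=\alpha\bar\alpha\theta-\alpha\bar n-\bar\alpha n+\theta^\sharp=(\theta-\kappa)(\theta-\kappa')=D(D+c).
\end{equation}
As $D^\tau=D$, this is the first assertion of \eqref{family}. Next, \eqref{pol} and \eqref{TS} give
\begin{align*}
N(P)&=\alpha^3\bar n-\alpha^2S(\theta)+\alpha nT(\theta)-n^2\\
&=-(n-\alpha\kappa)(n-\alpha\kappa')=-\rho(\rho+\alpha c).
\end{align*}
Also $Pw=\alpha\theta-n=\alpha D-\rho$. Therefore
\begin{align*}
P\,\omega(P,D,\bar\rho)&=\bar\rho N(P)D+\rho PP^\tau D^\sharp\\
&=-\rho\bar\rho(\rho+\alpha c)D+\rho N(D)(D+c)\\
&=-cN(D)(\alpha D-\rho)=-cN(D)\,Pw.
\end{align*}
If $P\ne0$, it follows that $\omega(P,D,\bar\rho)=-cN(D)w$. If $P=0$, then $\omega(P,D,\bar\rho)=0$. This proves \eqref{family}.

\vskip1mm\noindent
\emph{Step 4: the choice of $\rho$.}
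First we show that $c=0$ for at most two values of $\rho$. If $w=0$, then $P=0$ and $D=-\kappa$, so $c=\kappa\ne0$ by \eqref{PP}. If $w\neq0$, then $n\ne0$ and
\[
\kappa^2\alpha\bar\alpha=n\bar n+N(D)-\tr(\bar n\rho).
\]
So the condition $c=0$ prescribes the trace of $\bar n\rho$. Its norm is already prescribed, which leaves at most two possibilities.

By \eqref{D} and \eqref{param}, $A\cong J[Dd,\epsilon]$ for some $\epsilon\in K^1$. Put $\eta=\epsilon\rho_0/\bar\rho_0\in K^1$, and consider $\rho=\rho_0\eta\zeta^3$ with $\zeta\in K^1$. Each such $\rho$ satisfies
\[
\rho\bar\rho=N(D),\qquad \bar\rho/\rho=\epsilon\,(\eta\zeta^2)^{-3}.
\]
Since $K^1$ is infinite, we can choose $\zeta$ so that $c\ne0$.

Now put $g=P+D$ and $h=Px+Dx^*$. By \eqref{family}, \eqref{skew} and \eqref{crit},
\[
hg^*-gh^*=cDd\neq0,\qquad\tr(\bar\rho N(Xg+h))\in\cL.
\]
By \eqref{cubes}, $J[cDd,\bar\rho/\rho]\cong J[Dd,\epsilon]\cong A$, which is a division algebra. Lemma~\ref{element}, with $\bar\rho$ in place of $\beta$, yields $\xi\in A\setminus k$ with $\chi_\xi\in\cL$.
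\end{proof}

\begin{proof}[Proof of the theorem]
Let $A$ be an Albert division algebra, and write $A=J(B,\sigma,u,\mu)$ by {\bf 2.(b)}-(i). If $K$ is split, then $A$ contains $B_0^+$ for a central division $k$-algebra $B_0$ of degree $3$, and Wedderburn's theorem applies.

Suppose that $K$ is a field. Then $B$ is a division algebra, and by Wedderburn's theorem it contains a cyclic cubic extension of $K$. By {\bf 2.(c)}-(ii), hypothesis (1) of the proposition holds for $\cL=\cS$. Lemma~\ref{start} with $s=\iota u^{-1}$ shows that hypothesis (2) holds with $\beta=\iota$. So there is a $\xi\in A\setminus k$ with $\chi_\xi\in\cS$. By {\bf 2.(b)}-(iii) and {\bf 2.(c)}-(i), $k[\xi]$ is a cyclic cubic subfield of $A$.
\end{proof}

For the applications, we assume from now on that $\operatorname{char}(k)\ne2,3$. The first one shows that Springer's cyclic compositions account for all Albert algebras.

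\begin{corollary}
Every Albert algebra over $k$ is obtained by the Springer construction from a cyclic composition.
\end{corollary}
\begin{proof}
An Albert algebra $A$ contains a cyclic cubic \'etale subalgebra $L$. This is the theorem if $A$ is a division algebra, and $L=k\times k\times k$ will do if $A$ is reduced. The orthogonal complement of $L$ is a twisted composition over $L$ whose Springer construction is $A$ (\cite{KMRT}, \S38). A twisted composition over a cyclic cubic algebra comes from a cyclic composition (\cite{KMRT}, \S36).
\end{proof}

The next statement was proved in \cite{Th} with the structure group in place of the automorphism group.

\begin{corollary}
If $A$ is an Albert division algebra over $k$, then $\mathbf{Aut}(A)$ has a $k$-subgroup of type $^3D_4$.
\end{corollary}
\begin{proof}
By the theorem, $A$ has a cyclic cubic subfield. The subgroup fixing such a subfield pointwise is simply connected of type $^3D_4$ (\cite{KMRT}, \S\S38, 44).
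\end{proof}

Cyclic cubic fields are the cubic fields of discriminant $1$. For a general discriminant, the only obstruction to removing the isotopy comes from the trace form $Q_A(\xi)=T_A(\xi^2)$, where $T_A$ is the generic trace of $A$.

\begin{corollary}\label{disc}
Let $A$ be an Albert division algebra over $k$, and let $\Delta\in k^\times$. Then $A$ has a cubic subfield of discriminant $\Delta$ modulo squares if and only if some isotope of $A$ has one and $\langle1,2,2\Delta\rangle$ is a subform of $Q_A$.
\end{corollary}
\begin{proof}
A cubic field of discriminant $\Delta$ has trace form $\langle1,2,2\Delta\rangle$ (\cite{KMRT}, \S18), so the conditions are necessary. Conversely, assume that they hold. Let $\cL$ be the span of $X^3-9\Delta X$ and $X^2-\Delta$. The cubic $X^3-9\Delta X+t(X^2-\Delta)$ has discriminant $4\Delta(t^2+27\Delta)^2$. It therefore suffices to find $\xi\in A\setminus k$ with $\chi_\xi\in\cL$.

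Write $A=A_1^{(v)}$, where $A_1$ contains a cubic field $E$ of discriminant $\Delta$. Two elements of $A_1$ generate a subalgebra of dimension at most $9$, and a proper subalgebra of dimension greater than $3$ has the form $(B,\sigma_1)_+$ (\cite{J}, Chap.~IX). So $E$ and $v$ lie in such a subalgebra. Then $A_1$ is a second Tits construction on $(B,\sigma_1)$ (\cite{Mc}, Thm.~9), and its $v$-isotope $A$ has the form $J(B,\sigma,u,\mu)$ with the same $B$ (\cite{PR2}, Prop.~3.9). If $K$ is split, then $(B,\sigma)_+\cong(B,\sigma_1)_+$ contains $E$ and we are done. Assume that $K$ is a field. We check the two hypotheses of the proposition.

\vskip1mm\noindent
\emph{Hypothesis} (1). Choose $y\in E$ with $\chi_y=X^3+a_1X+a_0$ and $a_1\ne0$. After scaling $y$, we may assume that $-4a_1^3-27a_0^2=36a_1^2\Delta$. Put $t=-3a_0/(2a_1)$ and $x=y+t\in B\setminus K$. Then $\chi_x=X^3-9\Delta X+3t(X^2-\Delta)\in\cL$.

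\vskip1mm\noindent
\emph{Hypothesis} (2). Let $s=\iota u^{-1}$. The algebra $A_0=J[s,1]$ is reduced by {\bf 2.(b)}-(ii). The trace form of a second Tits construction does not involve the scalar parameter, so $Q_{A_0}\cong Q_A$ by \eqref{param}. Write $A_0=H_3(C,\Gamma)$, where $C$ is an octonion algebra with norm $n_C$ and $\Gamma=\operatorname{diag}(\gamma_1,\gamma_2,1)$. Then
\[
Q_{A_0}\cong\langle1,2,2\rangle\perp\langle2\rangle\otimes\psi,\qquad \psi=n_C\otimes\langle\gamma_1,\gamma_2,\gamma_1\gamma_2\rangle.
\]
By Witt cancellation, $\Delta=e^2+\gamma$, where $e\in k$ and $\gamma$ is zero or a value of $\psi$. If $\gamma=0$, put $\xi_0=\operatorname{diag}(e,0,-e)$. If $\gamma\ne0$, then by (\cite{L}, Thm.~X.1.10) the Pfister form $n_C\perp\psi$ is isometric to $n_C\otimes\langle1,\gamma\rangle\otimes\langle1,\gamma'\rangle$ for some $\gamma'$. Reduced Albert algebras are classified by $n_C$ and $n_C\perp\psi$ (\cite{GPR}, Thm.~41.21), so we may assume that $\gamma_1=\gamma$. In the usual matrix notation we then put $\xi_0=\operatorname{diag}(e,0,-e)+1[31]$. In both cases $\chi_{\xi_0}=X(X^2-\Delta)$. Hence $\chi_{3\xi_0}=f$, where $f=X^3-9\Delta X\in\cL$.

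For $(a,b)\in A_0=J[s,1]$, put $\nu=N(s)N(b)$ and $U=-bs^\sharp b^*$. We claim that some $(a,b)\in A_0$ has $\chi_{(a,b)}=f$ and $\nu\ne\bar\nu$. Over an algebraic closure $\bar k$ we have $B\otimes_k\bar k\cong M_3(\bar k)\times M_3(\bar k)$. There $b=(1,0)$ gives $U=0$ and $\nu\ne\bar\nu$, and we can choose $a$ with $\chi_a+\tr(\nu)=f$. By the coordinatization theorem, $G=\mathbf{Aut}(A_0)$ acts transitively over $\bar k$ on ordered triples of orthogonal primitive idempotents. Since $f$ is separable, the element just constructed therefore lies in the $G(\bar k)$-orbit of $3\xi_0$. The condition $\nu\ne\bar\nu$ is open, and $G(k)$ is Zariski dense in $G$ (\cite{B}, Cor.~18.3). The claim follows.

For such an element, put $m=a-\nu U^{-1}$ and $\beta=\bar\nu/(\bar\nu-\nu)$. Then $\tr(\beta)=1$ and
\[
m-m^*=(\bar\nu-\nu)U^{-1}=\frac{\nu-\bar\nu}{N(s)}\,(b^*)^{-1}sb^{-1}\sim s.
\]
Since $N(U)=\nu\bar\nu$, the formulas \eqref{aUnu} for this pair $(m,\beta)$ give back $a$, $U$ and $\nu$. By \eqref{basic} and \eqref{norm}, $\tr(\beta\chi_m)=f\in\cL$. The proposition now applies.
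\end{proof}

\end{document}
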